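\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ot}{\otimes}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\z}{\zeta}
\newcommand{\vp}{\varpi}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\Ker}{\operatorname{Ker}}
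\newcommand{\eu}[2]{\langle #1,#2\rangle}
\newcommand{\no}[1]{\mathopen{:}\,#1\,\mathclose{:}}

\begin{document}
\begin{center}
{\Large\bf Whittaker Vectors of Deformed $W$-algebras\\[2mm]
and Instantons of Types $D$ and $E$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
The $K$-theoretic AGT relation for pure gauge theory is proved in types $D$
and $E$. The Whittaker vector of the deformed $W$-algebra is constructed inside
the tensor product of a Verma module and the basic module of
$U_q(\widehat{\g})$. Its norm is shown to be the instanton partition function,
defined as the character of the Coulomb branch of the framed affine quiver.
A blow-up equation with a surface defect follows.
\end{abstract}

\section{Introduction}

In~\cite{HKMW}, vertex models with alternating spins were solved by identifying
the states of a half-infinite column with a tensor product $V(\la)\ot V(\mu)$
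of highest weight $U_q(\widehat{sl}_2)$ modules. For $\mu$ of level one, an
important part was played by the decomposition
\begin{equation}\label{GKO}
V(\la)\ot V(\La_i)=\bigoplus_\nu V(\nu)\ot\Omega^{\la,\La_i}_{\ \nu}
\end{equation}
and by the action of the deformed Virasoro algebra on the multiplicity spaces.
This action, found in~\cite{JS}, is the $q$-analogue of the coset
construction~\cite{GKO}. The deformed Virasoro algebra is the first of the
deformed $W$-algebras $W_{q_1,q_2}(\g)$ of~\cite{FR}, and a coset description
in higher rank was proposed in~\cite{FKO}.

The same algebras later appeared in gauge theory. According
to~\cite{AGT,Gai}, the norm of a Whittaker vector of a $W$-algebra is an
instanton partition function. For the undeformed algebras this was proved for
all simply-laced $\g$ in~\cite{BFN1}. The deformed, or $K$-theoretic, relation
was conjectured in~\cite{AY,Taki} and is known in type $A$~\cite{Yan,Neg}. To
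our knowledge it has not been proved in any other type. In type $A$ one has
explicit quadratic relations and a smooth resolution of the instanton moduli
space, and the known proofs depend on these.

In this paper we prove the relation in types $D$ and $E$ by using a
decomposition of the form~\eqref{GKO}. Let $T_i(z)=\sum_nT_{i,n}z^{-n}$ be the
fundamental currents of $W_{q_1,q_2}(\g)$, let $i_0$ be the trivalent node of
the Dynkin diagram, and let $h$ be the Coxeter number. We show that a generic
Fock module contains unique vectors $G_d$ of degree $d$, with $G_0$ the vacuum,
such that
\begin{equation}
T_{i,n}G_d=\de_{i,i_0}\de_{n,1}G_{d-1}\qquad(n\geq1).
\end{equation}
With the dual covectors $G_d^*$, the result is
\begin{equation}\label{MAIN}
G_d^*(G_d)=(q_1q_2)^{hd/2}\,Z_d(q_1,q_2;u).
\end{equation}

Here $Z_d$ is the $K$-theoretic $d$-instanton partition function, given by the
monopole formula of~\cite{CFHM}. By~\cite{BFN2}, it is the character of the
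coordinate ring of the Coulomb branch of the affine quiver with dimension
vector $d\de$ and one framing at the affine node. This is the definition of the
instanton moduli space that we adopt. The Coulomb branch is expected to be
isomorphic to the Uhlenbeck space, as it is in type $A$~\cite{NT}. We neither
use nor prove that comparison.

The argument has three parts.

(i) The $W$-algebra action on the multiplicity spaces.

Let $M(\la)$ be a generic Verma module and $L$ the basic module. We construct
currents on $M(\la)\ot L$ which commute with $U_q(\widehat\g)$, and we identify
them with the $T_i(z)$. The construction modifies that of the central elements
at the critical level~\cite{RS}. For $sl_2$, the resulting expression through
level-one vertex operators is of the kind found in~\cite{BG}.

(ii) Decomposition of a Whittaker vector of $U_q(\widehat\g)$.

We take a Whittaker vector of $M(\la)$ in the sense of~\cite{Sev,Et}, tensor it
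with the highest weight vector of $L$, and compute the norms of its components
in the multiplicity spaces. They are two-sided fermionic sums, among which is
$Z_d$. The method comes from~\cite{FFJMM}, where identities of this kind are
obtained.

(iii) The Whittaker conditions for the $W$-algebra.

We prove that these components are the vectors $G_d$, up to normalisation. This
is the central step. It rests on an inequality between the lengths of the
fundamental weights and the coefficients of the null root, which becomes an
equality exactly at the trivalent node. The same node is distinguished in the
spectral curves of relativistic Toda chains~\cite{BB}.

As a corollary we obtain a blow-up equation with a surface defect. Equations of
this type were proposed in~\cite{Nek20}. For $sl_2$ and $q=1$ they were derived
from the coset decomposition in~\cite{BFT}, which is the closest precedent for
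our approach.

The paper is arranged as follows. Section~\ref{sec2} contains the definitions
and the main theorem. In Section~\ref{sec3} we study a level-one intertwiner,
and in Section~\ref{sec4} we use it to carry out (i). Parts (ii) and (iii)
occupy Sections~\ref{sec5} and~\ref{sec6}. Section~\ref{sec7} is a summary.

\section{The Deformed $W$-algebra and the Instanton Sum}\label{sec2}

In this section, we define the two sides of~\eqref{MAIN} and state the theorem.

\subsection{Notation}

Let $\g$ be of type $D$ or $E$, with nodes $I$, root lattice $Q$, weight
lattice $P$ and fundamental weights $\vp_i$. The affine algebra has nodes
$\hat I=I\cup\{0\}$, simple roots $\al_j$, root lattice $\hat Q$ with positive
cone $\hat Q_+$, and null root $\de$. We have $(\rho,\al_j)=1$ for all
$j\in\hat I$. For $\be=\sum\be_j\al_j$ we put $|\be|=\sum\be_j$, so that
$|\de|=h$. A bar denotes the classical part of an affine weight.

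Let $\mathbf T=\mathrm{Hom}(P,\C^\times)$. We write $u^\mu$ for the value of
$u\in\mathbf T$ at $\mu$, and $x^\ga\in\mathbf T$ for the map
$\mu\mapsto x^{(\ga,\mu)}$. Fix a transcendental number $q=e^\hbar$ and a
complex weight $\la$ of level $k$, and set
\begin{equation}\label{par}
q_1=q^{2(k+h)},\quad q_2=q^{-2(k+h+1)},\quad p=q_1q_2=q^{-2},\quad
\z=qq_2=(qq_1)^{-1}.
\end{equation}
The word \emph{generic} means that $(k,\bar\la)$, or equivalently $q_1$ and
$u=q^{2(\bar\la+\bar\rho)}$, avoids a countable union of hypersurfaces. In
particular, $q$ and $q_1$ are then multiplicatively independent. We use
$[n]=(q^n-q^{-n})/(q-q^{-1})$, $(p)_n=\prod_{s=1}^n(1-p^s)$ and
$(p)_\be=\prod_j(p)_{\be_j}$.

\subsection{The currents}

Let $C_{ij}(q^m)=[m(\al_i,\al_j)]/[m]$ for $i,j\in I$, and let
$\tilde C(q^m)$ be the inverse matrix. The Heisenberg algebra of~\cite{FR} has
generators $y_{j,m}$ $(m\ne0)$ with
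\begin{equation}\label{heis}
[y_{i,m},y_{j,-m}]=-\frac{q^m}{m}(1-q_1^m)(1-q_2^m)\,\tilde C_{ij}(q^m)
\qquad(m>0),
\end{equation}
the other commutators being zero. For $u\in\mathbf T$, let $\cF_u$ be its Fock
module, on which
\[
Y_j(z)=u^{\vp_j}\no{\exp\Bigl(\sum_{m\neq0}y_{j,m}z^{-m}\Bigr)}.
\]
Put $a_{j,m}=\sum_lC_{jl}(q^m)y_{l,m}$, and let $A_j(z)$ be the monomial
$Y_j(qz)Y_j(z/q)\prod_{l}Y_l(z)^{-1}$, where $l$ runs over the neighbours of
$j$. Monomials are always normally ordered. The screening current is
\[
S_j(w)=\no{\exp\Bigl(\sum_{m\ne0}\frac{a_{j,m}w^{-m}}{q_1^m-1}\Bigr)}
\ :\ \cF_u\to\cF_{uq_2^{\al_j}}.
\]
Whenever $u^{\al_j}q_1^\sigma q_2=1$ with $\sigma\in\Z$, we have the screening
operator $Q_j=\oint w^{\sigma}S_j(w)\,dw/w$. The current $S_j(w)$ commutes with
$Y_l(z)$ for $l\neq j$. The products $Y_j(z)S_j(w)$ and $S_j(w)Y_j(z)$ are the
two expansions of
\begin{equation}\label{YS}
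q_2\,\frac{1-w/(\z z)}{1-w/(qz)}\no{Y_j(z)S_j(w)}.
\end{equation}

By a \emph{field} we mean a finite sum of terms $\no{P_\m\m}$. Here $\m$ is a
Laurent monomial in the $Y_j(q^nz)$, and $P_\m$ is a polynomial, with
coefficients independent of $u$, in the derivatives
$(z\partial_z)^s\log Y_j(q^nz)$ with $s\geq1$. A monomial is \emph{dominant} if
it has no negative exponent.

\begin{lem}\label{unique}
Let $q_1$ be generic. A nonzero field which commutes with all screening
operators contains a dominant monomial.
\end{lem}
\begin{proof}
Let $\m$ be a monomial of maximal weight in the field, and suppose that it
contains $Y_j(az)^{-1}$. By~\eqref{YS}, the commutator with $Q_j$ is a sum of
residues at points of the two disjoint sets $q^\Z z$ and $q^\Z\z z$.

The term $\no{P_\m\m}$ has a pole at $w_0=\z az$, because contraction with
$S_j(w)$ does not change the part of $P_\m$ of highest degree. The residue is
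$\no{\m S_j(w_0)}$ times a polynomial in derivatives of the $\log Y_l$ and of
$\log S_j$. It is nonzero, since these derivatives are linearly independent
linear forms in the oscillators.

Terms with different exponential factors are linearly independent. Now $S_j(w)$
is proportional to $\no{A_j(q_1w)S_j(q_1w)}$, and, as $q$ and $q_1$ are
independent, this gives the only coincidence among the exponential factors of
the residues. So our residue can be cancelled only by a term with monomial
$\m A_j(q_1w_0)$. That monomial has higher weight than $\m$, a contradiction.
\end{proof}

The \emph{fundamental current} $T_i(z)=\sum_nT_{i,n}z^{-n}$ is the field which
commutes with all screening operators and has $Y_i(z)$ as its only dominant
term. It is unique by the lemma. These are the currents of~\cite{FR}, also
known as $qq$-characters~\cite{Nek16,KP}. Their existence is obtained again in
Proposition~\ref{free}. The mode $T_{i,n}$ lowers the degree by $n$.

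\subsection{The partition function}

Let $\mathbf m$ run over the collections of integers
$m_{j,1}\geq\cdots\geq m_{j,d\de_j}$ $(j\in\hat I)$. Put
\[
\Delta(\mathbf m)=\frac12\sum_{\text{edges }\{j,l\}}\ \sum_{a,b}|m_{j,a}-m_{l,b}|
-\sum_j\sum_{a<b}|m_{j,a}-m_{j,b}|,
\]
where the edges are those of the affine Dynkin diagram. The monopole formula is
\begin{equation}\label{mono}
Z_d(q_1,q_2;u)=\sum_{\mathbf m}
\frac{p^{\Delta(\mathbf m)}\;u^{\sum_{j,a}m_{j,a}\bar\al_j}\;
\prod_aq_1^{\max(m_{0,a},0)}q_2^{\max(-m_{0,a},0)}}
{\prod_{j}\prod_{n\in\Z}(p)_{\#\{a\,:\,m_{j,a}=n\}}}.
\end{equation}
We shall see that it converges to a rational function when $|q_1|,|q_2|<1$ and
$u$ is unitary. We denote this rational function by the same symbol.

\begin{thm}\label{main}
Let $\g$ be of type $D$ or $E$, and let the parameters be generic. There are
unique vectors $G_d$ and covectors $G_d^*$ of degree $d\geq0$ for $\cF_u$,
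with $G_0$ the vacuum and $G_0^*$ its dual, such that
\begin{equation}\label{Wh}
T_{i,n}G_d=\de_{i,i_0}\de_{n,1}G_{d-1},\qquad
G_d^*T_{i,-n}=\de_{i,i_0}\de_{n,1}G^*_{d-1}
\end{equation}
for all $i\in I$ and $n\geq1$. They satisfy
\[
G_d^*(G_d)=(q_1q_2)^{hd/2}Z_d(q_1,q_2;u).
\]
\end{thm}

The uniqueness is a consequence of the next lemma.

\begin{lem}\label{nosing}
For generic parameters, no nonzero vector of positive degree in $\cF_u$ is
killed by all $T_{i,n}$ with $n\geq1$. The same holds for covectors and the
modes $T_{i,-n}$.
\end{lem}
\begin{proof}
In each degree this is a Zariski open condition on $u$. We shall see in
Proposition~\ref{free} that the monomials of $T_i(z)$ other than $Y_i(z)$ have
weights lower than $\vp_i$. Letting all $u^{\al_j}\to\infty$, we may therefore
replace $T_i(z)$ by $Y_i(z)$. If $Y_i(z)x$ has no negative power of $z$, the
same is true after the creation part of $Y_i(z)$ is removed. Hence $y_{i,m}x=0$
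for all $i$ and all $m>0$, and $x$ is a multiple of the vacuum. The argument
for covectors is the same.
\end{proof}

\section{Level-1 Intertwiners}\label{sec3}

In this section, we construct an intertwiner which carries a fundamental module
across the basic module, and we obtain $T_i(z)$ from its trace.

\subsection{Conventions}

Let $U=U_q(\widehat\g)$, with
\[
\Delta(e_j)=e_j\ot1+K_j\ot e_j,\qquad \Delta(f_j)=f_j\ot K_j^{-1}+1\ot f_j.
\]
An \emph{intertwiner} is a map commuting with all $e_j,f_j,K_j$. Highest weight
modules are graded so that $f_0$ has degree one, and a hat denotes completion
with respect to the degree. We use the Drinfeld currents~\cite{FJ,Beck}
\[
x_j^\pm(w)=\sum_nx^\pm_{j,n}w^{-n},\qquad
\phi_j^\pm(w)=K_j^{\pm1}\exp\Bigl(\pm(q-q^{-1})\sum_{m>0}H_{j,\pm m}w^{\mp m}\Bigr),
\]
with $e_j=x^+_{j,0}$ and $f_j=x^-_{j,0}$ for $j\in I$. The central element is
$C$.

Let $V=V_i$ be the fundamental module with highest monomial $Y_{i,1}$. Its
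highest weight vector $b_+$ satisfies $H_{j,m}b_+=\de_{ij}([m]/m)b_+$. By
\cite{FM}, every monomial of its $q$-character is $Y_{i,1}$ times a product of
factors $A_{j,q^n}^{-1}$, and only $Y_{i,1}$ is dominant. For fixed $i$, we
write $V_{(a)}$ for $V$ with $e_0,f_0$ replaced by $ae_0,a^{-1}f_0$.

The basic module $L=V(\La_0)$ has highest weight vector $v_0=e^0$.
By~\cite{FJ},
\[
L=\bigoplus_{\ga\in Q}L_\ga,\qquad L_\ga=\C[H_{j,-m}]_{m>0}\ot e^\ga,\qquad
[H_{i,m},H_{j,-m}]=\frac{[m]^2}{m}C_{ij}(q^m),
\]
\[
x_j^\pm(w)=\exp\Bigl(\pm\sum_{m>0}\frac{q^{\mp m/2}}{[m]}H_{j,-m}w^m\Bigr)
\exp\Bigl(\mp\sum_{m>0}\frac{q^{\mp m/2}}{[m]}H_{j,m}w^{-m}\Bigr)
e^{\pm\al_j}w^{\pm\partial_{\al_j}+1}.
\]
The vector $e^\ga$ has degree $(\ga,\ga)/2$ and weight
$\hat\ga=\La_0+\ga-\frac12(\ga,\ga)\de$. We write $L_\ga^{\leq d}$ for the part
of $L_\ga$ whose degree exceeds that of $e^\ga$ by at most $d$. The relations
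\eqref{heis} are realised on $L_\ga$ by
\begin{equation}\label{aH}
a_{j,m}=\frac{q^{-m/2}(1-q_1^m)}{[m]}H_{j,m},\qquad
a_{j,-m}=\frac{q^{3m/2}(q_2^m-1)}{[m]}H_{j,-m}\qquad(m>0).
\end{equation}

Let $\Theta=\sum_{\be\in\hat Q_+}\Theta_\be$, with $\Theta_0=1$ and
$\Theta_\be\in U^-_{-\be}\ot U^+_\be$, be the inverse of the quasi-$R$-matrix
of~\cite[Chapter 4]{Lus}. It satisfies
\begin{equation}\label{Theta}
\begin{aligned}
\Theta\,\Delta(e_j)&=(e_j\ot1+K_j^{-1}\ot e_j)\,\Theta,\\
\Theta\,\Delta(f_j)&=(f_j\ot K_j+1\ot f_j)\,\Theta.
\end{aligned}
\end{equation}
Let $R$ be $\Theta$, followed by multiplication by $q^{(\xi,\xi')}$ on vectors
of classical weights $\xi,\xi'$, followed by the flip. For a module $N$ of
level $l$ in category $\mathcal O$, it gives intertwiners
\begin{equation}\label{R}
R_{V,N}:V_{(a)}\ot N\to N\ot V_{(aq^{-l})},\qquad
R_{N,V}:N\ot V_{(a)}\to(V_{(aq^{-l})}\ot N)^\wedge.
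\end{equation}

Finally, we need the twist to the Drinfeld coproduct (\cite{KT}; see also
\cite[Section 3]{EKP}). There is a series $\Gamma=1+\sum\Gamma_\be$, with
$\Gamma_\be\in U^-_{-\be}\ot U^+_\be$ and with $\bar\be$ a nonzero sum of
positive roots of $\g$, such that $\Delta^D=\Gamma^{-1}\Delta\Gamma$ is given by
\begin{align*}
\Delta^DH_{j,m}&=H_{j,m}\ot C^{m/2}+C^{3m/2}\ot H_{j,m},\\
\Delta^DH_{j,-m}&=H_{j,-m}\ot C^{-3m/2}+C^{-m/2}\ot H_{j,-m},\\
\Delta^Dx_j^+(w)&=x_j^+(wC_2^{-1})\ot1+\phi_j^-(wC_1^{1/2}C_2^{-1})\ot x_j^+(w),\\
\Delta^Dx_j^-(w)&=x_j^-(w)\ot\phi_j^+(wC_1^{-1}C_2^{1/2})+1\ot x_j^-(wC_1^{-1}).
\end{align*}
Here $m>0$, $C_1=C\ot1$ and $C_2=1\ot C$. We have moved the Cartan factor of
the twist into $\Delta^D$.

\subsection{The intertwiner $X$}

In this subsection $\z$ is any nonzero number, and $q_1=(q\z)^{-1}$,
$q_2=\z/q$. Consider an intertwiner
\[
X:V_{(\z)}\ot L\to(L\ot V)^\wedge,
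\]
and put $\tX=\Gamma^{-1}X\Gamma$. Each matrix element of $\tX$ is a finite sum.
We regard $X$ and $\tX$ as elements of
$\mathrm{End}(V)\ot\mathrm{Hom}(L,\hat L)$. Suppressing the index $j$, the
intertwining relations for $\Delta^D$ read
\begin{gather}
\begin{aligned}{}
[H^L_m,\tX]&=q^{m/2}\z^m\tX H^V_m-q^{3m/2}H^V_m\tX,\\
[H^L_{-m},\tX]&=q^{-3m/2}\z^{-m}\tX H^V_{-m}-q^{-m/2}H^V_{-m}\tX,
\end{aligned}\label{H}\\
\tX x_V^+(q_1w)+\tX\phi_V^-(q_1w)x_L^+(w)
=x_L^+(w)\tX+\phi_L^-(q^{1/2}w)x_V^+(w)\tX,\label{E}\\
\tX x_V^-(w/\z)\phi_L^+(q^{1/2}w)+\tX x_L^-(w)
=x_L^-(w)\phi_V^+(w/q)\tX+x_V^-(w/q)\tX.\label{F}
\end{gather}

\begin{prop}\label{X}
The space of intertwiners $X$ is one-dimensional. It has an element for which
\begin{equation}\label{top}
b_+^*\tX b_+=\z^{(\ga,\vp_i)}\no{\exp\Bigl(\sum_{m\neq0}y_{i,m}\Bigr)}
\quad\text{on }L_\ga.
\end{equation}
\end{prop}
\begin{proof}
We first show that $\tX$ is determined by one matrix element. Apply $b_+^*$
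to~\eqref{F}. Since $b_+^*x^-_V=0$ and $\phi^+_L$ is invertible, this expresses
$b_+^*\tX x^-_{j,n}b$ in terms of $b_+^*\tX b$. The $x^-_{j,n}$ generate $V$
from $b_+$, so $b_+^*\tX$ is determined by $b_+^*\tX b_+$. In the same way,
\eqref{E} expresses $b^*x^+_{j,n}\tX$ in terms of $b^*\tX$. This determines all
of $\tX$.

By~\eqref{H} and~\eqref{aH}, $b_+^*\tX b_+$ acts on $L_\ga$ as a scalar $c_\ga$
times the exponential in~\eqref{top}. Take~\eqref{E} between $b_+^*$ and $b_+$.
For $j\ne i$ it gives $c_{\ga+\al_j}=c_\ga$. For $j=i$, the series
$b_+^*x_V^+(w)$ is killed by $w-q$. After multiplication by $w-q$, the matrix
element from $e^\ga$ to $e^{\ga+\al_i}$ gives
\[
-c_{\ga+\al_i}(1-w/\z)=c_\ga(w-\z).
\]
Hence $c_\ga=\z^{(\ga,\vp_i)}c_0$.

This argument works over any field containing $\C$ and $\z$. It expresses every
matrix element as $c_0$ times a fixed Laurent polynomial in $\z$. It therefore
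suffices to find a nonzero $X$ over $\C((\z))$, since we may then divide by
$c_0$ and specialise.

By~\cite[Theorem 3.3]{K05}, the submodule of $L\ot V(\vp_i)$ generated by the
tensor product of the extremal vectors maps onto the irreducible level-one
module with extremal weight $\La_0+\vp_i$, compatibly with global bases. Here
$V(\vp_i)$ is the extremal weight module, which is the affinization of
$V$~\cite{K02}. So the crystal of $L\ot V$ has a highest weight element. That
is, the crystal of $V$ has an element $b$ with
$\varepsilon_j(b)\leq(\La_0,\al_j)$ for all $j\in\hat I$. Its global basis
vector lies outside $\sum_jf_j^{(\La_0,\al_j)+1}V$.

Let $V^\vee$ be the contragredient module for the anti-automorphism
$e_j\mapsto K_jf_j$, $f_j\mapsto e_jK_j^{-1}$, which preserves $\Delta$. It is
again a fundamental module of highest weight $\vp_i$. Therefore both $V$ and
$V^\vee$ contain a nonzero weight vector killed by all
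$e_j^{(\La_0,\al_j)+1}$. By~\cite{DJO}, such a vector gives a nonzero
intertwiner
\[
\Phi:V(\La')\to(L\ot V)^\wedge,
\]
and likewise for $V^\vee$. Here $\La'$ is the level-one dominant weight with
$\bar\La'\in\vp_i+Q$. Transposing the map for $V^\vee$ and composing with
$R_{V,L}$, we get a nonzero intertwiner
$\Psi^*(\z):V_{(\z)}\ot L\to V(\La')^\wedge$.

The composite $\Phi\Psi^*(\z)$ has matrix elements in $\C((\z))$. It is nonzero
because the homogeneous components of the image of $\Psi^*$ span the
irreducible module $V(\La')$.
\end{proof}

From now on $X$ is normalised by~\eqref{top}, and $\z$ is as in~\eqref{par}.

\subsection{The trace of $\tX$}

\begin{prop}\label{free}
Let $q_1$ be generic. The current $T_i(z)$ exists, and its monomials are among
those of the $q$-character of $V_i$. For $u\in\mathbf T$, the homogeneous
components of $\tr_V(u\tX)$ on $L_\ga$ are the modes $T_{i,n}$ on
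$\cF_{u\z^\ga}$.
\end{prop}
\begin{proof}
Let $\mathcal A\subset\mathrm{End}(V)$ be the commutative algebra generated by
$\mathbf T$ and the $H_{j,m}$. For $g\in\mathcal A$, put $\tX[g]=\tr_V(g\tX)$.

\emph{Dependence on $\ga$.} Put $n_j=(\ga,\al_j)$. On $L$ we have
\[
e^{-\ga}x_j^\pm(w)e^\ga=(-w)^{\pm n_j}x_j^\pm(w),\qquad
e^{-\ga}K_je^\ga=q^{n_j}K_j.
\]
The module $V$ is determined by its highest monomial. So there is an invertible
operator $\pi$ on $V$, commuting with $\mathcal A$, such that
$\pi^{-1}x_j^\pm(w)\pi=(-qw)^{\pm n_j}x_j^\pm(w)$. Define $\tX'$ by
\[
e^{-\ga}\tX e^\ga=\pi\tX'\z^\ga\pi^{-1}.
\]
Substitution shows that $\tX'$ satisfies \eqref{H}--\eqref{F}
and~\eqref{top}. Hence $\tX'=\tX$, and
\begin{equation}\label{transl}
e^{-\ga}\tX[g]e^\ga=\tX[g\z^\ga].
\end{equation}
It remains to treat $\ga=0$.

\emph{The trace is a field.} Taking traces in~\eqref{H}, we get
\begin{equation}\label{Htr}
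\begin{aligned}{}
[H^L_{j,m},\tX[g]]&=q^{3m/2}(q_2^m-1)\tX[gH^V_{j,m}],\\
[H^L_{j,-m},\tX[g]]&=q^{-m/2}(q_1^m-1)\tX[gH^V_{j,-m}].
\end{aligned}
\end{equation}
Let $\omega(g)=v_0^*\tX[g]v_0$, a linear form on $\mathcal A$. It follows that
on $L_0$
\begin{equation}\label{expo}
\tX[g]=\omega\Bigl(g\no{\exp\Bigl(\sum_j\sum_{m\ne0}\frac{m}{[m]}H^V_{j,-m}\,y_{j,m}\Bigr)}\Bigr).
\end{equation}

Consider the generalised eigenspace of $\mathcal A$ belonging to a monomial
$\prod Y_{j,a}^{n_{j,a}}$. We claim that there, for all $m\neq0$,
\begin{equation}\label{Jordan}
\frac m{[m]}H^V_{j,m}=\sum_{a\in q^\Z}a^m\Bigl(n_{j,a}+\sum_{s\geq1}m^sN_{j,a,s}\Bigr),
\end{equation}
a finite sum in which the $N_{j,a,s}$ are commuting nilpotent operators. To see
this, let $\sigma_l$ be the shift $x^-_{l,n}\mapsto x^-_{l,n+1}$ on the span of
these operators in $\mathrm{End}(V)$. It is well defined and invertible, since
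$\sigma_l^{\pm1}$ is a multiple of $\mathrm{ad}\,H_{l,\pm1}$. On the vectors
$x^-_{l_1,n_1}\cdots x^-_{l_s,n_s}b_+$, the left hand side
of~\eqref{Jordan} acts as $\de_{ij}-\sum_tC_{jl_t}(q^m)\sigma_{l_t}^m$. Take the
Jordan decompositions of the $\sigma_{l_t}$. An eigenvalue $a$ contributes a
factor $A_{l_t,a}^{-1}$ to the monomial, so only $a\in q^\Z$ can occur. This
proves~\eqref{Jordan}.

Restore $z$ by means of the grading, replacing $y_{j,m}$ by $y_{j,m}z^{-m}$.
Equations~\eqref{expo} and~\eqref{Jordan} then show that $\tX[u]$ on $L_0$ is a
field on $\cF_u$ whose monomials occur in the $q$-character. By~\eqref{top},
its only dominant term is $Y_i(z)$.

\emph{Screening.} As in~\cite{JKOS}, we dress the Drinfeld current. Put
\[
\Pi(w)=\exp\Bigl(-(q-q^{-1})\sum_{m>0}\frac{q^{m/2}q_1^m}{1-q_1^m}H^L_{j,-m}w^m\Bigr).
\]
By~\eqref{aH}, $\Pi(w)x_j^+(w)=e^{\al_j}wS_j(w)$ on $L_0$. By the definition
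of $\Pi$ and by~\eqref{Htr},
\[
\Pi(w)\phi^-_L(q^{1/2}w)=K_j^{-1}\Pi(w/q_1),\qquad
\Pi(w)\tX[g\phi_V^-(q_1w)]=\tX[gK_j^{-1}]\Pi(w).
\]
Multiply~\eqref{E} on the left by $u\,\Pi(w)$ and take the trace over $V$. On
$L_0$ we obtain
\[
\tX[uq^{-\al_j}]\,\Pi(w)x_j^+(w)-\Pi(w)x_j^+(w)\,\tX[u]
=q^{-2}\,\Xi(w)-u^{-\al_j}\,\Xi(q_1w),
\]
where $\Xi(w)=\Pi(w/q_1)\tr_V(ux_V^+(w)\tX)$. By~\eqref{transl}, the first
trace on the left is our field on $\cF_{uq_2^{\al_j}}$. If
$u^{\al_j}q_1^\sigma q_2=1$, the coefficient of $w^{1-\sigma}$ on the right
vanishes. Thus the field commutes with $Q_j$, and so it is $T_i(z)$.
\end{proof}

\section{The $W$-algebra Action on the Multiplicity Spaces}\label{sec4}

In this section, we lift the currents to $N=M(\la)\ot L$. We write $M=M(\la)$,
and $v_\la$ for its highest weight vector.

\subsection{The currents on the tensor product}

Consider the composite intertwiner
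\[
V_{(q^k\z)}\ot M\ot L\xrightarrow{R_{V,M}}M\ot V_{(\z)}\ot L
\xrightarrow{\ X\ }(N\ot V)^\wedge\xrightarrow{R_{N,V}}(V_{(q^{-k-1})}\ot N)^\wedge,
\]
and define
\begin{equation}\label{cT}
\cT_i=\tr_V\bigl(R_{N,V}\,X\,R_{V,M}\;q^{2\bar\rho}\bigr),
\end{equation}
where $q^{2\bar\rho}$ acts on $V=V_i$. Each matrix element is a finite sum. Let
$\cT_{i,n}$ be the component of $\cT_i$ which lowers the degree by $n$.

The map $x\mapsto v_\la\ot x$ identifies $L$ with the space of coinvariants
$N/\sum_jf_jN$. Let $\Omega(\la,\ga)$ be the part corresponding to $L_\ga$, and
put $\kappa=2(\la+\rho)+\hat\ga$. Note that $\z=q^{-(\kappa,\de)}$.

\begin{prop}\label{coinv}
The operators $\cT_{i,n}$ are intertwiners. On $\Omega(\la,\ga)=L_\ga$, the
operator $\cT_i$ acts as $\tr_V(q^{\bar\kappa}X)$.
\end{prop}
\begin{proof}
The square of the antipode multiplies each $e_j$ by $q^{-2}$. Hence
$q^{2\bar\rho}$ is an isomorphism $V_{(a)}^{**}\to V_{(q^{-2h}a)}$. Since
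$q^k\z=q^{-2h}q^{-k-1}$, the trace~\eqref{cT} is a composite of intertwiners
with a coevaluation and an evaluation map. This proves the first statement.

On $V\ot v_\la$, the map $R_{V,M}$ reduces to the factor $q^{\bar\la}$. Modulo
$\sum_jf_jN$, the map $R_{N,V}$ reduces to the factor $q^{\bar\la+\ga}$. The
second statement follows.
\end{proof}

\subsection{Reflections}

By an \emph{isomorphism up to degree $d$} we mean a graded linear isomorphism
between the parts of degree at most $d$ above the vacua which respects all
matrix elements of the currents between these parts. The next lemma is a form
of the dynamical Weyl group symmetry of~\cite{EV}.

\begin{lem}\label{refl}
Fix $j\in\hat I$, $\ga$ and $d$. Define $\la'$ and $\ga'$ by
$\la'+\rho=s_j(\la+\rho)$ and $\hat\ga'=s_j\hat\ga$. If $q^{(\kappa,\al_j)}$
avoids a certain finite set, then $\Omega(\la,\ga)$ and $\Omega(\la',\ga')$ are
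isomorphic up to degree $d$.
\end{lem}
\begin{proof}
Let $U_j\cong U_q(sl_2)$ be generated by $e=e_j$, $f=f_j$ and $K=K_j$. Fix an
integer $g$. For finite-dimensional $U_j$ modules $V,E,E'$ and an intertwiner
$B:V\ot E\to E'\ot V$, put $T_B(x)=\tr_V(K^xB)$. We look for isomorphisms of
weight spaces $A_E:E[g]\to E[-g]$, natural in $E$, such that
\begin{equation}\label{rank1}
A_{E'}T_B(x)=T_B(-x)A_E\qquad\text{for all }B.
\end{equation}

Formula~\eqref{cT}, written for $U_j$ with $B$ in place of $X$, gives an
intertwiner $M\ot E\to M\ot E'$ which is natural in the highest weight module
$M$. Let $M_n$ be the Verma module of highest weight $n-1$. As in
Proposition~\ref{coinv}, this intertwiner acts on the part $E[g]$ of
$\Coker(f|M_n\ot E)$ as $T_B(n+g/2)$. For a large integer $n$, put
$P_n=M_n/M_{-n}$. There are isomorphisms
\begin{align*}
E[g]&=\Coker(f|M_n\ot E)[n+g-1]\cong\Coker(f|P_n\ot E)[n+g-1]\\
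&\cong\Ker(f|P_n\ot E)[1-n-g]\cong\Coker(f|M_{-n}\ot E)[-n-g-1]=E[-g].
\end{align*}
The middle one is given by $f^{n+g-1}$ on highest weight vectors, and the last
one is the connecting homomorphism. All are natural, so~\eqref{rank1} holds for
$x=n+g/2$.

Now restrict $V$ to the modules $V_i$, and $E,E'$ to irreducible modules of
bounded dimension. Then~\eqref{rank1} is a finite linear system for finitely
many scalars $A_E$, with coefficients Laurent polynomial in $q^x$. The values
of $q^x$ for which it has a solution with no zero entry form a constructible
set. We have shown that this set is infinite, so its complement is finite.

Apply this with $g=(\hat\ga,\al_j)$, taking for $E=E'$ the sum of the
$\al_j$-strings of weight spaces of $L$ which meet $L_\ga^{\leq d}$. Then
$E[g]=L_\ga^{\leq d}$ and $E[-g]=L_{\ga'}^{\leq d}$. If $j\neq0$, the block of
$X$ on $E$ is a $U_j$-intertwiner. If $j=0$, the same is true of
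$X\z^{\bar\al_0/2}$. In both cases the truncation of
$\tr_V(q^{\bar\kappa}X)$ is $T_B(x)$ with $x=(\kappa,\al_j)/2$, once the
factor orthogonal to $\bar\al_j$ is absorbed into $B$. Replacing $\kappa$ by
$s_j\kappa$ changes $x$ to $-x$ and leaves $B$ unchanged. By naturality, $A_E$
preserves the grading.
\end{proof}

\begin{prop}\label{iso}
Let $\la$ be generic and $u=q^{2(\bar\la+\bar\rho)}$. For all $\ga$ and $d$,
the space $\Omega(\la,\ga)$ with the operators $\cT_{i,n}$ is isomorphic up to
degree $d$ to $\cF_{uq_1^{-\ga}}$ with the operators $T_{i,n}$.
\end{prop}
\begin{proof}
Translation by $\be\in Q$ in the affine Weyl group adds $(k+h)\be$ to $\bar\la$
and $\be$ to $\ga$. It does not change $uq_1^{-\ga}=q^{\bar\kappa}\z^\ga$. By
Lemma~\ref{refl}, we may therefore assume that $(\ga,\al_j)>d$ for all
$j\in I$.

Let $\be$ occur in $\Gamma$. An element of $U^+_\be$ maps $L_\ga$ to
$L_{\ga+\bar\be}$ without raising the degree. The degree of $e^{\ga+\bar\be}$
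exceeds that of $e^\ga$ by more than $d$, so this element kills
$L_\ga^{\leq d}$. Similarly, $U^-_{-\be}$ kills the covectors supported on
$L_\ga^{\leq d}$. Thus $X=\Gamma\tX\Gamma^{-1}$ and $\tX$ have the same matrix
elements on $L_\ga^{\leq d}$. Now apply Propositions~\ref{free}
and~\ref{coinv}.
\end{proof}

\begin{coro}\label{vac}
The operator $v_0^*Xv_0\in\mathrm{End}(V)$ is the identity on the extremal
weight vectors of $V$.
\end{coro}
\begin{proof}
It commutes with $U_q(\g)$, so it acts on all extremal weight vectors by one
scalar. By Proposition~\ref{iso}, $\tr_V(u\,v_0^*Xv_0)$ is the vacuum
eigenvalue of $T_{i,0}$ on $\cF_u$. The coefficient of $u^{\vp_i}$ in this
eigenvalue is $1$.
\end{proof}

\section{Whittaker Vectors and Fermionic Sums}\label{sec5}

In this section, $\la$ is generic and $\mu$ is a dominant integral weight of
any level. The quantum Casimir operator then separates the weights of
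$M(\la)\ot V(\mu)$, and this module is a direct sum of irreducible Verma
modules. Following~\cite{FFJMM}, we decompose a Whittaker vector accordingly.
We give the proofs because we need the exact normalisations.

\subsection{Whittaker vectors of $U_q(\widehat\g)$}

The affine Dynkin diagram is a tree. Split its nodes into two sets $I_\pm$ so
that every edge joins $I_+$ to $I_-$. Define a bilinear form on $\hat Q$ by
$\eu{\al_j}{\al_j}=1$, by $\eu{\al_j}{\al_l}=-1$ for adjacent $j\in I_+$ and
$l\in I_-$, and by zero on the other pairs of simple roots. Then
$\eu\al\be+\eu\be\al=(\al,\be)$. Using divided powers, put
\[
f_\pm^{(\be)}=\prod_{j\in I_\pm}f_j^{(\be_j)},\qquad
f^{(\be)}=f_-^{(\be)}f_+^{(\be)},
\]
and define $e_\pm^{(\be)}$ and $e^{(\be)}$ in the same way. These elements, and
all families indexed by $\be$ below, are zero for $\be\notin\hat Q_+$. The
rank-one commutation relation gives
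\begin{equation}\label{ef}
[e_j,f^{(\be)}]=f^{(\be-\al_j)}\,
\frac{q^{1-\eu\be{\al_j}}K_j-q^{\eu\be{\al_j}-1}K_j^{-1}}{q-q^{-1}}.
\end{equation}

\begin{lem}\label{theta}
There are unique vectors $\theta_\be$ and covectors $\theta^*_\be$ of weight
$\la-\be$ for $M(\la)$, with $\theta_0=v_\la$ and $\theta_0^*=v_\la^*$, such
that
\begin{equation}\label{whit}
e_j\theta_\be=q^{\eu{\al_j}\be}\theta_{\be-\al_j},\qquad
\theta^*_\be f_j=q^{\eu\be{\al_j}}\theta^*_{\be-\al_j}.
\end{equation}
Moreover,
\begin{equation}\label{rec}
\theta_\be=\sum_{\al+\eta=\be}\chi(\al,\eta)f^{(\eta)}\theta_\al,
\end{equation}
where
\[
\chi(\al,\eta)=(q-q^{-1})^{|\eta|}\,
q^{\frac12(\eta,\eta)-(\la,\eta)+(\al,\eta)+\eu\eta\al+(\al,\al)-2(\la+\rho,\al)}.
\]
\end{lem}
\begin{proof}
Uniqueness follows from the irreducibility of $M(\la)$. Since
$\chi(\be,0)\ne1$ for $\be\neq0$, we may define $\theta_\be$ recursively
by~\eqref{rec}. For $\al+\eta=\be-\al_j$, put
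$n=(\la-\al,\al_j)-\eu\eta{\al_j}$. Then
\begin{align*}
\chi(\al,\eta+\al_j)&=(q-q^{-1})q^{\eu{\al_j}\be-n}\chi(\al,\eta),\\
q^{\eu{\al_j}{\al+\al_j}}\chi(\al+\al_j,\eta)&=q^{\eu{\al_j}\be-2n}\chi(\al,\eta),
\end{align*}
and therefore
\[
q^{\eu{\al_j}{\al+\al_j}}\chi(\al+\al_j,\eta)+[n]\chi(\al,\eta+\al_j)
=q^{\eu{\al_j}\be}\chi(\al,\eta).
\]
Apply $e_j$ to~\eqref{rec}, using~\eqref{ef}, the last identity and induction
on $|\be|$. We find
\[
\bigl(1-\chi(\be,0)\bigr)\bigl(e_j\theta_\be-q^{\eu{\al_j}\be}\theta_{\be-\al_j}\bigr)=0.
\]
This proves the first relation in~\eqref{whit}. To construct $\theta_\be^*$,
exchange $I_+$ and $I_-$ and use the Shapovalov form.
\end{proof}

On these vectors $\Theta$ reduces to ordered monomials, as in~\cite{Sev}.

\begin{lem}\label{cox}
Put $\varkappa_\be=(q-q^{-1})^{|\be|}q^{(\be,\be)/2}$. Then
\[
(1\ot v_\la^*)\,\Theta_\be\,(1\ot\theta_\be)=\varkappa_\be f^{(\be)},\qquad
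(\theta^*_\be\ot1)\,\Theta_\be\,(v_\la\ot1)=\varkappa_\be e^{(\be)}.
\]
\end{lem}
\begin{proof}
Call the left hand sides $F_\be$ and $E_\be$. For $x\in U^+_{\be-\al_j}$,
\eqref{whit} gives
$v_\la^*e_jx\theta_\be=q^{\eu\be{\al_j}}v_\la^*x\theta_{\be-\al_j}$. Hence the
first relation in~\eqref{Theta} gives
\[
[e_j,F_\be]=q^{\eu{\al_j}\be}F_{\be-\al_j}K_j-q^{\eu\be{\al_j}}K_j^{-1}F_{\be-\al_j}.
\]
By~\eqref{ef}, $\varkappa_\be f^{(\be)}$ satisfies the same recursion. For
$\be\neq0$, an element of $U^-_{-\be}$ which commutes with all $e_j$ is zero.
This proves the first formula. Similarly, the second relation
in~\eqref{Theta} gives
\[
[E_\be,f_j]=q^{\eu\be{\al_j}}K_jE_{\be-\al_j}-q^{\eu{\al_j}\be}E_{\be-\al_j}K_j^{-1}.
\]
The anti-automorphism $e_j\leftrightarrow f_j$ turns this into the previous
recursion with $I_+$ and $I_-$ exchanged. The second formula follows.
\end{proof}

\subsection{The norms}

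Put $t_j=q^{2(\la+\rho,\al_j)}$ and $t^\be=\prod_jt_j^{\be_j}$, and let $tp^\al$
denote the point with coordinates $t_jp^{(\al,\al_j)}$. On families of rational
functions $(A_\be(t))_{\be\in\hat Q_+}$, define an associative product and an
automorphism by
\[
(A*B)_\be(t)=\sum_\al A_\al(t)B_{\be-\al}(tp^\al),\qquad
(\sD A)_\be=p^{(\be,\be)/2}t^\be A_\be.
\]
Let $\sE_\be=1/(p)_\be$, and define $\sJ$ by $\sJ_0=1$ and
\begin{equation}\label{ferm}
\sJ=\sD\sJ*\sE,\qquad\text{that is,}\qquad
\sJ_\be=\sum_{\eta\leq\be}\frac{p^{(\eta,\eta)/2}t^\eta}{(p)_{\be-\eta}}\,\sJ_\eta.
\end{equation}
This is the fermionic recursion of~\cite{FFJMM}. For its relation to spaces of
quasi-maps, see~\cite{BF}. Put $\epsilon=-q(q-q^{-1})^2$.

\begin{lem}\label{J}
We have $\theta_\be^*(\theta_\be)=\epsilon^{|\be|}q^{(\la,\be)}\sJ_\be(t)$.
\end{lem}
\begin{proof}
By~\eqref{whit},
\[
\theta_\be^*f^{(\eta)}=\frac{(q-q^{-1})^{|\eta|}\,q^{\eu\be\eta-\sum_j\eta_j^2}}{(p)_\eta}\,
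\theta^*_{\be-\eta}.
\]
Define $\sJ'_\be$ by
$\theta_\be^*(\theta_\be)=\epsilon^{|\be|}q^{(\la,\be)}\sJ'_\be$. Applying
$\theta_\be^*$ to~\eqref{rec}, we obtain
\[
p^{(\be,\be)/2}t^\be\sJ'_\be=\sum_\eta
\frac{(-1)^{|\eta|}p^{\sum_j\eta_j(\eta_j-1)/2}}{(p)_\eta}\,\sJ'_{\be-\eta}.
\]
By Euler's identity for the two $q$-exponentials, this says that
$\sD\sJ'=\sJ'*\sE^{-1}$. Hence $\sJ'=\sJ$.
\end{proof}

The module $M(\la)\ot V(\mu)$ is the direct sum of its singular vectors and of
the images of the $f_j$. Let $w_\al$ be the singular component of
$\theta_\al\ot v_\mu$, and let $w_\al^*$ be the restriction of
$\theta_\al^*\ot v_\mu^*$ to the singular vectors.

\begin{prop}\label{norm}
We have $w^*_\al(w_\al)=\epsilon^{|\al|}q^{(\la,\al)}\sN_\al(t)$, where
\begin{equation}\label{bilin}
\sN_\al(t)=\sum_{\be}\sJ_\be(t)\,(\sD\sJ)_{\al-\be}(t^{-1}p^{\mu-\al}).
\end{equation}
These functions satisfy
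\begin{equation}\label{blow0}
\sJ_\be(t)=\sum_\al\sN_\al(t)\,\sJ_{\be-\al}(tp^{\al-\mu}).
\end{equation}
\end{prop}
\begin{proof}
Define $\sN_\al$ by the first formula. The vectors $\theta_\be\ot v_\mu$
satisfy~\eqref{whit}. The covectors $\theta^*_\be\ot v^*_\mu$ satisfy it with
an extra factor $q^{-(\mu,\al_j)}$. Write $M(\la)\ot V(\mu)$ as the sum over
$\al$ of $M(\la+\mu-\al)$ tensored with the space of singular vectors of that
weight. By the uniqueness in Lemma~\ref{theta},
\begin{align*}
\theta_\be\ot v_\mu&=\sum_\al q^{\eu{\be-\al}\al}\,\theta^{(\al)}_{\be-\al}\ot w_\al,\\
\theta^*_\be\ot v^*_\mu&=\sum_\al q^{\eu\al{\be-\al}-(\mu,\be-\al)}\,
\theta^{(\al)*}_{\be-\al}\ot w^*_\al,
\end{align*}
where the superscript $(\al)$ refers to $M(\la+\mu-\al)$. Pairing these
equations and using Lemma~\ref{J} gives~\eqref{blow0}.

Let $\sK$ be the inverse of $\sJ$ for the product $*$. Then~\eqref{blow0} is
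equivalent to
\[
\sN_\al(t)=\sum_\be\sJ_\be(t)\,\sK_{\al-\be}(tp^{\be-\mu}).
\]
By~\eqref{ferm}, $\sD\sK=\sE*\sK$. So the functions
$\sK'_\be(t)=\sK_\be(tp^{-\be})$ satisfy
\[
\sK'_\be=p^{(\be,\be)/2}t^{-\be}\sum_{\eta\leq\be}\frac{\sK'_\eta}{(p)_{\be-\eta}}.
\]
This is also the recursion for $(\sD\sJ)_\be(t^{-1})$. Hence
$\sK_\be(t)=(\sD\sJ)_\be(t^{-1}p^{-\be})$, which gives~\eqref{bilin}.
\end{proof}

\begin{prop}\label{NZ}
For $\mu=\La_0$ we have $\sN_{d\de}=Z_d(q_1,q_2;u)$, where
$u=q^{2(\bar\la+\bar\rho)}$.
\end{prop}
\begin{proof}
For $\al=d\de$, the two arguments in~\eqref{bilin} are given by
\[
t^\eta=q_1^{\eta_0}u^{\bar\eta},\qquad
(t^{-1}p^{\La_0})^\eta=q_2^{\eta_0}u^{-\bar\eta}.
\]
Let $|q_1|,|q_2|<1$ and let $u$ be unitary. For $\eta>0$, either
$(\eta,\eta)>0$ or $\eta_0>0$. So the iteration of~\eqref{ferm} converges
absolutely at both arguments, and
\[
\sN_{d\de}=\sum\frac1{(p)_{d\de-\eta^+_1-\eta^-_1}}\prod_{s\geq1}
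\frac{p^{(\eta^+_s,\eta^+_s)/2}q_1^{\eta^+_{s,0}}u^{\bar\eta^+_s}}{(p)_{\eta^+_s-\eta^+_{s+1}}}\cdot
\frac{p^{(\eta^-_s,\eta^-_s)/2}q_2^{\eta^-_{s,0}}u^{-\bar\eta^-_s}}{(p)_{\eta^-_s-\eta^-_{s+1}}}.
\]
The sum is over pairs of eventually vanishing sequences
$\eta_1^\pm\geq\eta_2^\pm\geq\cdots$ in $\hat Q_+$ with
$\eta_1^++\eta_1^-\leq d\de$.

Such pairs correspond bijectively to the collections $\mathbf m$
in~\eqref{mono}, by $\eta^\pm_{s,j}=\#\{a:\pm m_{j,a}\geq s\}$. Write each
$|m-m'|$ as the number of half-integers lying between $m$ and $m'$. The
half-integer $\pm(s-\frac12)$ then contributes
\[
-\tfrac12(\eta_s^\pm,d\de-\eta_s^\pm)=\tfrac12(\eta_s^\pm,\eta_s^\pm)
\]
to $\Delta(\mathbf m)$. The two sums therefore agree term by term.
\end{proof}

\section{The Whittaker Vector of the $W$-algebra}\label{sec6}

In this section, we take $\mu=\La_0$ and prove Theorem~\ref{main}. The singular
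vectors of $N$ are identified with its coinvariants, compatibly with the
$\cT_{i,n}$. So $w_{d\de}$ and $w^*_{d\de}$ are a vector and a covector of
degree $d$ for $\Omega(\la,0)$.

\subsection{The trivalent node}

The roots $\bar\al_j$ with $j\in I_+$ are mutually orthogonal, and so are those
with $j\in I_-$. Put
\[
\tau=\frac12\sum_{j\in I_+}\de_j\bar\al_j=-\frac12\sum_{j\in I_-}\de_j\bar\al_j.
\]
Then $(\tau,\bar\al_j)=\pm\de_j$ for $j\in I_\pm$, and
\[
4(\tau,\tau)=2\sum_{j\in I_\pm}\de_j^2=\sum_{j\in\hat I}\de_j^2.
\]
The following table lists the diagonal entries of the inverse Cartan matrix.
\[
\begin{array}{c|c|c|l}
\g&\sum_j\de_j^2&(\vp_{i_0},\vp_{i_0})&(\vp_i,\vp_i),\ i\neq i_0\\\hline
D_r&4(r-2)&r-2&1,2,\dots,r-3,\ r/4,\ r/4\\
E_6&24&6&4/3,\ 4/3,\ 2,\ 10/3,\ 10/3\\
E_7&48&12&3/2,\ 2,\ 7/2,\ 4,\ 6,\ 15/2\\
E_8&120&30&2,\ 4,\ 6,\ 8,\ 12,\ 14,\ 20
\end{array}
\]
Thus $(\vp_i,\vp_i)\leq(\tau,\tau)$, with equality only for $i=i_0$.

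\begin{lem}\label{bound}
Let $\be\geq n\de$ with $n\geq1$. If $f^{(\be)}$ or $e^{(\be)}$ acts
nontrivially on $V_i$, then $i=i_0$, $n=1$ and $\be=\de$. On $V_{i_0}$, the
operator $f^{(\de)}$ kills all weight spaces except possibly that of weight
$\tau$, and $e^{(\de)}$ kills all except possibly that of weight $-\tau$.
\end{lem}
\begin{proof}
Both factors $f_\pm^{(\be)}$, or both factors $e_\pm^{(\be)}$, act
nontrivially. So each of the two vectors $\sum_{j\in I_\pm}\be_j\bar\al_j$ is a
difference of weights of $V_i$. All these weights have length at most that of
$\vp_i$. Hence, for both signs,
\[
4n^2(\tau,\tau)\leq2\sum_{j\in I_\pm}\be_j^2\leq4(\vp_i,\vp_i)\leq4(\tau,\tau).
\]
This forces $n=1$, $\be=\de$ and $i=i_0$. Two weights of length at most that of
$\tau$ can differ by $2\tau$ only if they are $\tau$ and $-\tau$. This gives
the last statement.
\end{proof}

\begin{prop}\label{key}
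There are constants $c,c^*$ such that, for all $i\in I$, $n\geq1$ and $\be$,
\begin{align*}
\cT_{i,n}(\theta_\be\ot v_0)&=\de_{i,i_0}\de_{n,1}\;c\,q^{\eu\be\de}\,
\theta_{\be-\de}\ot v_0,\\
(\theta^*_\be\ot v^*_0)\cT_{i,-n}&=\de_{i,i_0}\de_{n,1}\;c^*q^{\eu\de\be}\,
\theta^*_{\be-\de}\ot v^*_0.
\end{align*}
Their product is $cc^*=(q-q^{-1})^{2h}q^{k+2h}$.
\end{prop}
\begin{proof}
As families indexed by $\be$, both sides of the first equation satisfy the
first relation in~\eqref{whit}. For the left hand side this holds because
$\cT_{i,n}$ is an intertwiner, and for the right hand side it follows from
$\eu\de\de=0$. Such a family is determined by its images under
$v_\la^*\ot1:N\to L$. Indeed, a nonzero singular vector of $N$ has a nonzero
image, since $M$ is irreducible.

The image of $\cT_{i,n}(\theta_\be\ot v_0)$ has weight $\La_0-\be+n\de$, so it
vanishes unless $\be\geq n\de$. Now use~\eqref{cT}. The map $R_{N,V}$ acts on
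$N$ through $U^-$, and $X$ does not act on $M$. So only the component of
$R_{V,M}(b\ot\theta_\be)$ along $v_\la$ contributes to the image. By
Lemma~\ref{cox}, this component contains the factor $f^{(\be)}b$. By
Lemma~\ref{bound}, the image vanishes unless $i=i_0$, $n=1$ and $\be=\de$. In
that case it has weight $\La_0$, and we write it as $c\,v_0$. This proves the
first equation.

The covectors in the second equation are determined in the same way by their
restrictions to $v_\la\ot L$. On $v_\la$, the map $R_{V,M}$ reduces to a Cartan
factor. For $x\in U^-_{-\be}$ we have
\[
(\theta_\be^*\ot v_0^*)\Delta(x)=q^{-\be_0}\,\theta_\be^*x\ot v_0^*.
\]
So by Lemma~\ref{cox}, $R_{N,V}$ contributes the factor
$q^{-\be_0}\varkappa_\be e^{(\be)}$ on $V$. The second equation now follows
from Lemma~\ref{bound}.

It remains to compute $cc^*$. If $\tau$ were not a weight of $V=V_{i_0}$, we
would have $c=0$. Then $w_\de$ would be killed by all $\cT_{i,n}$ with
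$n\geq1$. By Proposition~\ref{iso} and Lemma~\ref{nosing} it would vanish,
contradicting $w_\de^*(w_\de)\neq0$, which follows from
Propositions~\ref{norm} and~\ref{NZ}. So $\tau$ is a weight. It has the length
of $\vp_{i_0}$, and is therefore extremal.

Let $b$ span the weight space of $\tau$. Since $(\tau,\bar\al_j)=\pm\de_j$ for
$j\in I_\pm$, the vector $b'=f_+^{(\de)}b$ is extremal of weight $-\tau$, and
$f_-^{(\de)}b'=sb$ with $s\ne0$. Moreover $e_+^{(\de)}b'=b$ and
$e_-^{(\de)}b=s^{-1}b'$. Thus, on $V$,
\[
f^{(\de)}b=sb,\qquad e^{(\de)}b'=s^{-1}b'.
\]
In the formula for $c$, the element $f^{(\de)}$ acts on $V_{(q^k\z)}$, and it
contains $f_0$ once. Collecting the Cartan factors and using
Corollary~\ref{vac}, we get
\[
c=\varkappa_\de\,u^{\tau}\,(q^k\z)^{-1}s,\qquad
c^*=\varkappa_\de\,u^{-\tau}\,q^{-1}s^{-1},
\]
where $u=q^{2(\bar\la+\bar\rho)}$. Finally, $\varkappa_\de=(q-q^{-1})^h$ and
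$q^k\z=q^{-k-2h-1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Passing to singular components in Proposition~\ref{key}, we obtain, for
$n\geq1$,
\begin{equation}\label{ww}
\cT_{i,n}w_\al=\de_{i,i_0}\de_{n,1}\,c\,q^{\eu\al\de}w_{\al-\de},\qquad
w^*_\al\cT_{i,-n}=\de_{i,i_0}\de_{n,1}\,c^*q^{\eu\de\al}w^*_{\al-\de}.
\end{equation}
Take $\al=d\de$. Under the isomorphisms of Proposition~\ref{iso}, the vectors
$c^{-d}w_{d\de}$ and the covectors $(c^*)^{-d}w^*_{d\de}$ satisfy~\eqref{Wh} up
to any given degree. By Lemma~\ref{nosing} the solution is unique, so these
finite solutions are compatible and define $G_d$ and $G_d^*$ for all $d$. By
Propositions~\ref{norm}, \ref{NZ} and~\ref{key},
\[
G_d^*(G_d)=\Bigl(\frac{\epsilon^hq^k}{cc^*}\Bigr)^dZ_d=(-q^{-1})^{hd}Z_d.
\]
The number $h$ is even and $q^{-2}=q_1q_2$. The theorem is proved.
\hfill$\square$

\subsection{The blow-up equation}

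The other multiplicity spaces lead to the same functions $Z_d$. For $\ga\in Q$,
put $\al_\ga=\La_0-\hat\ga$, and let $\sN_\al$ be given by~\eqref{bilin} with
$\mu=\La_0$.

\begin{coro}\label{blowup}
We have $\sN_{\al_\ga+d\de}=\sN_{\al_\ga}\,Z_d(q_1,q_2;uq_1^{-\ga})$, and
\[
\sJ_\be(t)=\sum_{\ga\in Q}\sum_{d\geq0}\sN_{\al_\ga}(t)\,
Z_d(q_1,q_2;uq_1^{-\ga})\,\sJ_{\be-\al_\ga-d\de}(tp^{-\hat\ga}).
\]
\end{coro}
\begin{proof}
The vectors $w_{\al_\ga+d\de}$ lie in $\Omega(\la,\ga)$. By~\eqref{ww},
Proposition~\ref{iso} and Lemma~\ref{nosing}, they are proportional to the
vectors $G_d$ of $\cF_{uq_1^{-\ga}}$, and similarly for the covectors. Since
$\eu\al\de+\eu\de\al=0$, we find
\[
w^*_{\al_\ga+d\de}(w_{\al_\ga+d\de})
=w^*_{\al_\ga}(w_{\al_\ga})\,(cc^*)^d\,G_d^*(G_d).
\]
Theorem~\ref{main} and Proposition~\ref{norm} now give the first formula. We
have $w_\al=0$ unless $\La_0-\al$ is a weight of $L$, that is, unless
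$\al=\al_\ga+d\de$ with $d\geq0$. So the second formula is~\eqref{blow0}.
\end{proof}

\section{Summary}\label{sec7}

We have worked with the tensor product of a generic Verma module and the basic
module of $U_q(\widehat\g)$, for $\g$ of type $D$ or $E$. The
operators~\eqref{cT} act on its multiplicity spaces as the fundamental currents
of the deformed $W$-algebra. A Whittaker vector of $U_q(\widehat\g)$, tensored
with the highest weight vector of the basic module, decomposes into Whittaker
vectors of the $W$-algebra. Their norms are given by the monopole
formula~\eqref{mono}. This proves the $K$-theoretic AGT relation for the
Coulomb branch model of the instanton moduli space, together with the blow-up
equation of Corollary~\ref{blowup}.

Two directions remain open.
\begin{enumerate}
\item Proposition~\ref{norm} holds when the second factor has any level, as in
the alternating spin models of~\cite{HKMW}. At level $l$, the
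sums~\eqref{bilin} should describe instantons on $\C^2/\Z_l$. To obtain an
analogue of Theorem~\ref{main}, one needs to identify the algebra generated by
the corresponding operators~\eqref{cT}.

\item For non-simply-laced $\g$, the level-one modules are no longer sums of
Fock spaces. Section~\ref{sec3} would have to be replaced by a different
argument.
\end{enumerate}

\end{document}
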